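\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\step}[1]{\medskip\noindent{\it Step #1 }}

\begin{document}
\title{Stationary Linear Response and Fourier's Law for Hard Spheres with
Boundary Reservoirs in the Boltzmann--Grad Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
{\footnotesize
\begin{quote}
{\bf Abstract} We consider deterministic hard spheres in a convex vessel which
exchanges particles with a reservoir. There is no noise and no force inside the
vessel, and the mean free path is arbitrary. We prove that the Green--Kubo
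coefficients of the boundary currents converge, in the Boltzmann--Grad limit, to
those of the stationary linearized Boltzmann equation. Time may tend to infinity
before the number of particles does. Fourier's law in linear response follows
when the mean free path is then sent to zero.
\end{quote}
}

\section{Introduction}

Since Lanford's theorem \cite{La75}, the passage from particle systems to the
Boltzmann equation has been studied mainly for the initial value problem.
Stationary problems are less well understood, see \cite{EM20}. They require
control of the particle system over times which are arbitrarily long compared
with any function of the number of particles.

In \cite{CP96} and \cite{CPW98} this control is obtained for stochastic
collisions and a large mean free path. The stationary solution of the resulting
smeared equation is shown in \cite{Lo17} to be bounded from below and above. For
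independent particles among fixed scatterers, stationary transport laws are
derived in \cite{LS78} and \cite{BNPP15}. For hard spheres, the linearized
Boltzmann equation is derived for long times in \cite{BGSS23}, and the nonlinear
one in \cite{DHM24}. A stochastic wall is treated for short times in
\cite{LB21}. In these three papers time is fixed or diverges slowly with the
number of particles. Fourier's law for the stationary Boltzmann equation itself
is studied in \cite{EGKM13}. Its derivation for interacting Hamiltonian
particles which are driven only at the boundary is a well-known problem, see
\cite{BLR00}.
\medskip

The present paper returns to the question behind \cite{CPW98} and \cite{Lo17},
whether the stationary Boltzmann equation describes a particle system at
infinite time. We take Newtonian hard spheres of diameter $\ve$ and density
$\lambda\ve^{-2}$. There is no smearing, no velocity cut-off, and no smallness
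condition on $\lambda$. The reservoir is perturbed at time zero, and we measure
the first order change of a current through the boundary. Its average over times
of order $1/p$ is the Green--Kubo coefficient $K_\ve(p)$ of (\ref{K}). The
objective is to prove
\[
K_\ve(p)\longrightarrow K\qquad\mbox{as }(\ve,p)\to(0,0),
\]
with no relation between $\ve$ and $p$, where $K$ is given by the stationary
linearized Boltzmann equation. This is Theorem \ref{main}. Theorem \ref{fourier}
deduces that, for large $\lambda$, the heat current is
$-\kappa\ve^{-2}\nabla\theta$ with a harmonic temperature $\theta$. To our
knowledge these are the first such results for interacting deterministic
particles at an arbitrary mean free path.

Two restrictions should be kept in mind. We differentiate with respect to the
perturbation before time tends to infinity, and we claim nothing about finite
perturbations. Moreover, the boundary absorbs and emits particles, whereas the
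diffusive wall of \cite{CPW98} conserves their number.
\medskip

The difficulty is that the particle system might possess almost conserved
quantities. These would be invisible on bounded time intervals and could still
change the stationary current. We rule out their influence in three basic steps.
All three concern an auxiliary Markov chain which, at short intervals, replaces
the particles that have not interacted by fresh ones.

The first step, Lemma \ref{compare}, shows that a function which changes slowly
under the true dynamics also changes slowly under this chain. The reason is that
fast particles from the reservoir eject particles anywhere in the vessel, at a
rate which is small but independent of $\ve$. The second step, Lemma
\ref{contract}, shows that the chain forgets the past input at a fixed geometric
rate. The third step, Lemma \ref{forget}, shows that it forgets this input even
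when the initial state is known. Section 3 contains the necessary estimates on
collisions, and Section 4 treats bounded times.

\section{Hard Spheres with Boundary Reservoirs}

Let $\Omega\subset\R^3$ be bounded, open, and convex, with smooth boundary, outer
normal $n$, and diameter $d$. We assume $0\in\Omega$. Fix $\lambda>0$ and put
\[
\mu:=\lambda\ve^{-2},\qquad M(v):=(2\pi)^{-3/2}e^{-|v|^2/2},\qquad z=(x,v).
\]
On $\Sigma_\pm:=\{(x,v)\in\partial\Omega\times\R^3:\pm v\cdot n(x)>0\}$ we use
the measure $d\sigma:=M|v\cdot n|\,dS\,dv$. We specify the following.

\begin{itemize}
\item[(i)] Particles move along straight lines in $\R^3$. Two particles with
centers in $\Omega$ collide when their distance is $\ve$. With the unit vector
$e$ joining the centers, the new velocities are
\[
v'=v-((v-v_*)\cdot e)e,\qquad v_*'=v_*+((v-v_*)\cdot e)e .
\]
Outside of $\Omega$ there is no interaction. A particle which reaches
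$\partial\Omega$ from outside is an {\it arrival}. It enters unless a center in
$\Omega$ is within distance $\ve$, in which case it is reflected specularly.
Leaving $\Omega$, or being reflected, is a {\it departure}. By convexity each
particle arrives and departs at most once.

\item[(ii)] The {\it equilibrium} is the Poisson process on $\R^6$ of intensity
$\mu M\,dz$, conditioned on no two centers in $\Omega$ being within distance
$\ve$. The {\it state} $Z_t$ is the configuration inside $\Omega$. Its law is
denoted by $\pi$.

\item[(iii)] Let $u$ on $\Sigma_-$ and $\vp$ on $\Sigma_+$ be measurable and
bounded in modulus by $C(1+|v|^2)$. Let $U_t$ be the sum of $u$ over the arrivals
in $[0,t]$, and $V_t$ the sum of $\vp$ over the departures in $[0,t]$, both
centered at equilibrium. Multiply the intensity of the arrivals after time zero
by $e^{su}$. The derivative at $s=0$ of the expectation of $V_t$ is then the
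equilibrium covariance $\E[U_tV_t]$. The {\it Green--Kubo coefficient} is
\begin{equation}\label{K}
K_\ve(p):=\frac{p^2}{\mu}\int_0^\infty e^{-pt}\,\E[U_tV_t]\,dt,\qquad p>0 .
\end{equation}
This is the Abel mean of the response per unit time, divided by $\mu$.

\item[(iv)] The {\it linearized collision operator} is
\[
Lg(v):=\int_{\R^3}\int_{S^2}((v-v_*)\cdot e)_+M(v_*)
\big(g(v')+g(v_*')-g(v)-g(v_*)\big)\,de\,dv_* .
\]
The {\it stationary problem} and its coefficient are
\begin{equation}\label{stat}
v\cdot\nabla_xg=\lambda Lg\ \mbox{ in }\Omega\times\R^3,\qquad
g=u\ \mbox{ on }\Sigma_-,\qquad K:=\int_{\Sigma_+}\vp g\,d\sigma .
\end{equation}
\end{itemize}

\begin{remark}\label{poisson}
For finitely many particles, (i) is a billiard flow. It is defined almost
everywhere, as in Chapter 4 of \cite{CIP94}. It preserves energy and Lebesgue
measure and is reversible under $v\mapsto-v$. Only finitely many particles meet
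$\overline\Omega$ in a bounded time interval. Hence the equilibrium is stationary
and reversible. The arrivals after time $t$ form a Poisson process of intensity
$\mu\,dt\,d\sigma$ which is independent of the past, so $Z_t$ is a Markov process.
By reversibility, the departures also form a Poisson process of intensity
$\mu\,dt\,d\sigma$.
\end{remark}

\begin{remark}\label{known}
We use the following known facts. The operator $L$ is symmetric in $L^2(M\,dv)$,
commutes with rotations, and has the kernel spanned by $1,v,|v|^2$. If $g^\perp$
is the component orthogonal to the kernel, then
$-\int gLg\,M\,dv\ge c\int(1+|v|)|g^\perp|^2M\,dv$. See Chapter 7 of
\cite{CIP94}. Problem (\ref{stat}) has a unique solution with
$(1+|v|)^{1/2}g\in L^2(M\,dz)$ and traces in $L^2(\sigma)$. Existence follows,
for example, from the exponential $L^2$ decay of the evolution with zero inflow
\cite{Gu10}.
\end{remark}

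Constants $C,c>0$ may depend on $\Omega,\lambda,u,\vp$, but never on $\ve$ or $p$.
Dependence on a time horizon is indicated by a subscript. The symbol $o(1)$
refers to $\ve\to0$ with all other parameters fixed.

\section{Analysis of Clusters and of Perturbations}

Besides the {\it real} particles we use {\it ghosts}, which always move freely.
Two particles of any type {\it touch} at time $t$ if both are in
$\overline\Omega$ and their distance is at most $\ve$. On finite sets $\gamma$ of
particles, with no two real centers in $\Omega$ within distance $\ve$, introduce
the measure and the {\it size}
\[
d\nu:=\sum_n\frac{\mu^n}{n!}\prod_{i=1}^nM(v_i)\,dz_i,\qquad
b(\gamma):=\sum_{i\in\gamma}(B+|v_i|^2),\qquad B:=10^4 ,
\]
where $\nu$ includes a sum over the types. Both are invariant when $\gamma$
evolves in isolation. For a time interval $J$, call $\gamma$ {\it $J$-connected}
if the graph of its touches during $J$ is connected. In this section the
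constants $C$ do not depend on the small number $\delta$, and $\ve\le\delta$.

\begin{lemma}\label{cluster}
If $\delta=\delta(\Omega,\lambda)>0$ is small, then for every interval $J$ of
length at most $\delta$, every $t\in J$, and every $f\ge0$,
\begin{equation}\label{dens}
\int_{J\mbox{\scriptsize-connected}}e^{b(\gamma)/8}\sum_{i\in\gamma}f(z_i(t))\,d\nu
\le C\mu\int f(z)e^{-|v|^2/4}\,dz .
\end{equation}
If only sets of at least two particles are counted, the right-hand integrand may
be multiplied by $C(|J|+\ve)(1+|v|)$. The same holds with $\R^3$ in place of
$\Omega$.
\end{lemma}

\begin{proof}
{\it Step 1 } A bound of the form (\ref{dens}) controls how often connected sets
begin to touch a given trajectory $y$. We call such an event a {\it merger}. It
occurs in one of three ways. A particle of the set reaches distance $\ve$ from
$y$; or it crosses $\partial\Omega$ within distance $\ve$ of $y$; or it is within
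distance $\ve$ when $y$ crosses $\partial\Omega$ or when the observation starts.

Apply (\ref{dens}) just before the merger to thin layers along a sphere of radius
$\ve$ and along a piece of $\partial\Omega$ of area $O(\ve^2)$. By Fatou's lemma,
the first two kinds have weighted measure at most
\begin{equation}\label{rate}
C\lambda(1+|\dot y|)\,dt .
\end{equation}
The third kind has weighted measure at most $C\mu\ve^3=C\lambda\ve$. Several sets
may be attached at once at a boundary crossing or at the start. Since $\nu$ is a
product measure, this amounts to a factor $e^{C\lambda\ve}$.

\step{2} Let $c_J(\gamma)\le2|\gamma|$ count the arrivals and departures during
$J$. We prove (\ref{dens}) with the larger weight
\[
w_J(\gamma):=\exp\Big\{\Big(\frac14-\frac{|J|}{8\delta}\Big)b(\gamma)
+2|\gamma|-c_J(\gamma)\Big\}
\]
and the constant $2e^{2+B/4}$, by induction on an upper bound for $|\gamma|$. For
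$J=\{t\}$, a sum over spanning trees gives the one-particle term times
$1+O(\lambda\ve)$.

Now let the interval grow from $\{t\}$ to $J$, first to the left and then to the
right. Follow the connected part $A$ which contains the marked particle. It grows
by mergers at the moving endpoint with smaller connected sets. On the current
interval these sets evolve independently of $A$. Thus the measure factorizes, and
the marked point $z_i(t)$ is not affected. The weight is multiplicative.

By Step 1 and the induction hypothesis, mergers of the first two kinds increase
the weighted measure at a relative rate of at most $C\lambda b(A)$. The weight
decreases at the rate $b(A)/(8\delta)$, which is larger for small $\delta$. A
factor $e^{C\lambda\ve}$ at a boundary crossing of $A$ is compensated by the
increase of $c_J$. Hence the weighted measure does not increase, which proves
(\ref{dens}). For the second assertion, estimate the first merger of the marked
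particle separately by Step 1. If $\Omega$ is replaced by $\R^3$, the boundary
terms are absent.
\end{proof}

We divide time into {\it windows} of length $\delta$. A {\it germ} of the window
$[0,\delta]$ is a particle, given at time $0$, whose free path meets
$\overline\Omega$ during the window. Starting from a state, add the real germs
outside of $\Omega$ and all ghost germs, as independent Poisson processes of
intensity $\mu M\,dz$. The components of the touch graph of the window are the
{\it clusters}. In a {\it plain window} the next state consists of the real
particles in $\Omega$ at time $\delta$. This is the true dynamics. In an
{\it exchange window} we first change the type of every one-particle cluster.

Let the initial state have law $\pi$. Then the set $\omega$ of clusters is a
{\it hard-core gas}. This means that it is a Poisson process, of intensity $\nu$
restricted to connected sets of germs, conditioned on no two of them touching.
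This description of the dynamics is used in \cite{BGSS22}. The change of types
$\omega\mapsto\tilde\omega$ preserves the law $\Prob$ of $\omega$. Consequently
both kinds of window preserve $\pi$, and both are reversible under $v\mapsto-v$.

From now on, $\nu$ refers to clusters. Write $\gamma\nsim\gamma'$ if $\gamma$ and
$\gamma'$ touch. By Step 1 above,
\begin{equation}\label{touch}
\int_{\gamma'\nsim\gamma}e^{b(\gamma')/8}\,d\nu(\gamma')\le C\ell(\gamma),\qquad
\ell(\gamma):=\sum_{i\in\gamma}\Big(\ve+\int_0^\delta
1_{\overline\Omega}(x_i)(1+|v_i|)\,dt\Big).
\end{equation}
We have $\ell(\gamma)\le4\delta b(\gamma)$. By Schur's test with the weight $b$,
the kernel $1_{\gamma\nsim\gamma'}$ has norm at most $1/2$ on $L^2(\nu)$ if
$\delta$ is small. For a single particle $z$ we have $\ell(z)\le d+2\delta$,
whatever its speed.

Let $r_\gamma(\omega)$ be the indicator that $\gamma$ touches no cluster of
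$\omega$. The Mecke formula \cite{LP18} gives
\begin{equation}\label{mecke}
\E\sum_{\gamma\in\omega}f(\gamma,\omega-\gamma)=\E\int r_\gamma
f(\gamma,\omega)\,d\nu .
\end{equation}
Let $\omega^z$ be $\omega$ without the clusters which touch the free path of $z$.
Let $Q_z$ be the measure $\sum_{k\ge0}\nu^{\otimes k}/k!$ on families $\Gamma$ of
clusters which touch $z$ and do not touch each other. In the same way,
\begin{equation}\label{Q}
\E f(\omega^z,\omega-\omega^z)=\int\E[r_zr_\Gamma f(\omega,\Gamma)]\,dQ_z(\Gamma),
\qquad\int e^{b(\Gamma)/8}\,dQ_z\le e^{C\ell(z)} .
\end{equation}
This also holds for a cluster $\gamma$ in place of $z$. The choice $f=1$ gives
$\E r_\gamma\ge e^{-C\ell(\gamma)}$.

For functions $f(\omega)$ and fields $a_\gamma(\omega)$ put
\[
D_\gamma f:=f(\omega+\gamma)-f(\omega),\qquad
D^*a:=\sum_{\gamma\in\omega}a_\gamma(\omega-\gamma)-\int r_\gamma a_\gamma\,d\nu .
\]
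By (\ref{mecke}), $\E[fD^*a]=\E\int r_\gamma a_\gamma D_\gamma f\,d\nu$. Let
$r_{\gamma\gamma'}:=r_\gamma r_{\gamma'}(1-1_{\gamma\nsim\gamma'})$. If $a$
vanishes outside a set $\mathcal S$ of clusters, let
\[
\|a\|_{\mathcal S}^2:=\E\int_{\mathcal S}r_\gamma a_\gamma^2\,d\nu+
\E\iint_{\mathcal S^2}r_{\gamma\gamma'}(D_{\gamma'}a_\gamma)^2\,d\nu\,d\nu .
\]
A norm without a subscript is the $L^2$ norm. The next lemma is the Bochner
argument of \cite{BCDP06}.

\begin{lemma}\label{calc}
Consider a hard-core gas on a set $\mathcal S$, with finite intensity and with an
exclusion kernel of norm at most $1/2$. Then $\|D^*a\|^2\le2\|a\|^2_{\mathcal S'}$
whenever $a$ vanishes outside $\mathcal S'\subset\mathcal S$. Every centered
$G\in L^2$ can be written as $G=D^*a$ with $\|a\|_{\mathcal S}^2\le2\|G\|^2$. In
particular, $\|G\|^2\le2\,\E\int r_\gamma(D_\gamma G)^2d\nu$.
\end{lemma}

\begin{proof}
Compute $D_\gamma D^*a$ and apply (\ref{mecke}). This gives
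\begin{equation}\label{iso}
\|D^*a\|^2=\E\int r_\gamma a_\gamma^2+\E\iint r_{\gamma\gamma'}
D_{\gamma'}a_\gamma\,D_\gamma a_{\gamma'}+\E\iint1_{\gamma\nsim\gamma'}
r_\gamma a_\gamma\,r_{\gamma'}a_{\gamma'} .
\end{equation}
In modulus, the last term is at most half of the first. The first claim follows.
For $a=Df$ the middle integrand is a square, so that
$\|D^*Df\|^2\ge\frac12\|Df\|_{\mathcal S}^2$. It suffices to check this for bounded
$f$ supported on boundedly many points. These functions form a core, since the
intensity is finite. The kernel of $D^*D$ consists of the constants. Hence $D^*D$
is invertible on centered functions, and we take $a=D(D^*D)^{-1}G$.
\end{proof}

The lemma applies to the gas of clusters, also with a restricted intensity. It
applies as well to $\pi$, which is a hard-core gas of single particles with a
kernel of norm $O(\ve)$.
\medskip

We turn to perturbations. Fix a finite sequence of windows, each plain or
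exchange, and start from $\pi$. A {\it seed} is a finite set of additional real
germs of one window. We run two copies of the chain, with and without the seed,
using the same incoming germs and ghosts. For two seeds we run four copies.
Outcomes in which an inserted particle overlaps a real particle in $\Omega$ are
discarded.

The {\it cloud} at time $t$ is the smallest set of particles with the following
properties. It contains the seeds and the cloud of the preceding window. With a
particle, it contains every particle touched by it, in some copy, during the
current window up to time $t$. Particles outside the cloud behave in all copies
as if the cloud were absent.

The {\it history} of the cloud lists the germs of its particles in the windows in
which they joined. It determines their trajectories in all copies. Let $b$ be the
total size of these germs, $b_j$ its value after window $j$, and $b_0$ the size of
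the seeds. In each copy, $b$ bounds the sum of $|v|^2$ over the present and the
removed particles of the cloud. Let $\Lambda$ be the product over the windows of
the measures $\sum_n(\mu M\,dz)^{\otimes n}/n!$, restricted to germs which all
join the cloud when no other particles are present.

\begin{lemma}\label{cloud}
(a) The law of the history is bounded by $\Lambda$.

(b) Given the history up to some time in a window, let $\beta$ be the sum of
$1+\delta|v|^2$ over the copies and over the cloud particles present in them. The
$\Lambda$-integral of $\exp\{(\mbox{increase of }b)/16\}$ over the continuations
to the end of the window is at most $e^{\eta\beta}$, where $\eta=C\sqrt\delta$.

(c) For small $\delta$ and all $j,q\ge1$ we have $\E b_j^q\le C_{j,q}b_0^q$.
\end{lemma}

\begin{proof}
(a) Suppose that, at the start of a window, the joint law of the history and of
the state outside the cloud is bounded by $\Lambda\otimes\pi$. Remove the germs
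which join during this window. By the Mecke formula, the joint law of these germs
and of the remaining ones is bounded by the product measure times $\Prob$. The
remaining germs evolve on their own, and the window preserves $\pi$. So the bound
holds at the start of the next window.

(b) At time $t\in[0,\delta]$ the cloud grows by mergers with sets which are
connected up to time $t$. Give such a set $\gamma$ the weight $e^{b(\gamma)/8}$.
By (\ref{rate}), the weighted rate is at most $C_1\delta^{-1/2}\beta$. In
addition, there is at most one factor $e^{C_1\ve}$ for each particle in each copy.
Let $k\le\beta$ be the number of such factors which are still to come. A merger
with $\gamma$ raises $\beta$ and $k$ by at most $4b(\gamma)$. For small $\delta$,
the integral of
\[
\exp\{b/16+C_1\delta^{-1/2}(\delta-t)\beta+C_1\ve k\}
\]
therefore does not increase with $t$.

(c) We use growing thresholds, as in the pruning of \cite{BGS16}. Let
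$4\eta\le1/512$ and $m\ge b_0$. By (a), (b), and $\beta\le4b$, the probability that
$j$ is the first index with $b_j>4^jm$ is at most
\[
\exp\Big\{\frac{m}{16}+\frac1{512}\sum_{i<j}4^im-\frac{4^jm}{16}\Big\}\le
e^{-m/8}.\qedhere
\]
\end{proof}

We now fix $\delta<1$ so small that all of the above holds and that
\begin{equation}\label{eta}
4(2d+6)\eta\le1/512 .
\end{equation}
All estimates remain valid for shorter windows, and for plain windows without
ghosts.

Call a history {\it regular} if the following holds in each copy.
\begin{itemize}
\item[(R1)] Two cloud particles present in a window are within distance $\ve$ only
while both are in $\Omega$.
\item[(R2)] The multigraph on the cloud, with an edge for each pair and each window
in which this pair of cloud particles touches, has no cycle.
\end{itemize}
Define $\Lambda^*$ in the same way as $\Lambda$, with two changes. The particles
collide and touch everywhere in $\R^3$. At the end of a window, in each copy, an
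arbitrary subset of the cloud particles is kept and declared real, and we sum over
these choices. By (R1), the restriction of $\Lambda$ to regular histories is
bounded by $\Lambda^*$. The measure $\Lambda^*$ is translation invariant, and
Lemma \ref{cloud} (b) holds for it within each window.

For two seeds, consider also their separate clouds, each formed without the other
seed. They {\it meet} when they first share a particle or have touching
trajectories. Until then the joint cloud is their union, and neither cloud is
affected by the other seed.

\begin{remark}\label{meet}
Let both seeds be single germs, integrated with respect to $M\,dz$, and let both
clouds be regular until they meet. Stop them just before they meet, and continue
them to the end of the window without further mergers. These pairs of histories
are dominated by $\Lambda^*\otimes\Lambda^*$. If the joint size after the meeting
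is at most $b$, two of their particles come within distance $b\ve$. For given
histories, the translations of the second one for which this happens in a given
window fill a volume of at most $C\ve^2b^5$. Thus the integration over the
position of the second seed yields the factor $C\ve^2b^5$. Lemma \ref{cloud} (b)
applies to the continuation of the joint cloud.
\end{remark}

\begin{lemma}\label{generic}
Fix the number of windows and an upper bound for all sizes.

(a) Let the seed be one germ, integrated with respect to $M\,dz$. The irregular
histories have $\Lambda$-measure $o(1)$.

(b) Let $(z,\Gamma)$ have the measure $M\,dz\,dQ_z$ in one window. Take $z$ and the
real particles of $\Gamma$ in $\Omega$, at one end of this window, as two seeds.
Let time run away from the window. The histories in which the two clouds meet
have measure $o(1)$. The same holds if $\Gamma$ is one particle which is allowed
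to collide with $z$.

(c) In Remark \ref{meet}, the histories in which the clouds meet and the joint
cloud is irregular have measure $o(\ve^2)$.
\end{lemma}

\begin{proof}
All these objects, including the marked sets of Lemma \ref{cluster}, are assembled
from single particles by a bounded number of mergers. Call an assembly
{\it simple} if two conditions hold. First, each merger is caused by just two
particles reaching distance $\ve$. Second, two distinct particles of one part, in
whichever copies, are within distance $\sqrt\ve$ only during a time interval
around a merger which they cause, and during this interval they are in $\Omega$.
A simple history is regular. In (b), simplicity excludes a meeting.

\step{1} A simple assembly is determined by finitely many discrete choices, one
line in space-time, and parameters $(t,e,v_*)$ for each merger. At a merger the
relative position of the two parts has the volume element
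$\ve^2|(v-v_*)\cdot e|\,dt\,de$, and $\mu\ve^2=\lambda$. So the measure is at most a
constant times Lebesgue measure on a bounded set of parameters. In (c) there is an
additional factor $\ve^2$.

For fixed parameters the velocities do not depend on $\ve$, and the positions
converge with an error $O(\ve)$. In the limit we obtain lines and vertices whose
incidence graph is a tree. A vertex carries two lines, or four if there is a
collision in some copy. The collision map preserves Lebesgue measure. Therefore
the null sets of parameters do not depend on the line at which the tree is rooted.

For almost all parameters, the vertices have distinct times and lie neither on
$\partial\Omega$ nor at the end of a window. Lines through a common vertex have
distinct velocities, and each line meets $\partial\Omega$ at most twice. We claim
that, moreover, two lines without a common vertex do not meet. We use induction
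on their distance in the tree.

Choose a line between them in the tree and pass to its rest frame. Write the two
lines as $y_1(t)$ and $y_2(t)$. By the induction hypothesis they do not vanish at
the same time. Rotating the branch which contains $y_1$ preserves Lebesgue measure
of the parameters. The rotations $R$ with $Ry_1(t)=y_2(t)\ne0$ for some $t$ lie on a
one-parameter family of circles in $SO(3)$. This is a null set, and the claim
follows.

\step{2} We use induction on the number of particles. Thus the connected sets
which are attached to the growing part may be taken to be simple, with an error
$o(1)$. In (c) the same applies to the two histories under $\Lambda^*$, with an
error $o(\ve^2)$ by Remark \ref{meet}. Consider the first violation of simplicity
in the order of the construction. Up to that moment the parametrization of Step 1
applies.

Mergers at a boundary crossing or at the start of an observation have measure
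$O(\ve)$, plus a constant times the time spent by the growing part within distance
$C\ve$ of $\partial\Omega$. This tends to zero. For the meeting in (c) the same bound
holds with the factor $\ve^2$. Any other violation is impossible for small $\ve$
at each parameter outside the null set of Step 1, so dominated convergence
applies.

The bound is uniform in the position of a marked particle, because the argument
also applies along any convergent sequence of such positions. Finally, the
mergers after the first violation contribute a bounded factor, by Lemmas
\ref{cluster} and \ref{cloud} (b).
\end{proof}

\begin{remark}\label{chaos}
Let $W$ be the sum, over the departures in finitely many windows, of a function of
at most quadratic growth. Write $W(S)$ for its value in the copy with the seed
$S$. Then $|W(S)-W(\emptyset)|\le Cb$. The second difference
\[
W(S\cup S')-W(S)-W(S')+W(\emptyset)
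\]
vanishes unless the clouds meet. Its fourth moment is bounded by Lemma
\ref{cloud} (c) and (\ref{Q}). In the situation of Lemma \ref{generic} (b), it
therefore tends to zero in $L^2$.
\end{remark}

\section{Response over Bounded Times}

The following lemma is a version, with a boundary, of the convergence of
equilibrium covariances in \cite{BGSS23}.

\begin{lemma}\label{finite}
For every $T>0$,
\[
\limsup_{\ve\to0}\big|\mu^{-1}\E[U_TV_T]-TK\big|\le C\sqrt T .
\]
\end{lemma}

\begin{proof}
{\it Step 1 } For $t\le T$, let $h_\ve(t,z)$ be the expected change of $V_t$ when the
particle $z$ is added at time zero. The change is taken to be zero if $z$ is in
$\Omega$ and overlaps a particle there. By Lemma \ref{cloud} (c),
$|h_\ve|\le C_T(1+|v|^2)$. The Mecke formula and stationarity give
\begin{equation}\label{cov}
\mu^{-1}\E[U_TV_T]=\int_0^T\int_{\Sigma_-}u\,h_\ve(t,\cdot)\,d\sigma\,dt .
\end{equation}
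Take a first window of length $\tau\le\min(\delta,t)$, without ghosts, and put
$z_\tau:=(x+\tau v,v)$. Compare the evolution in which $z$ is added at time zero
with the one in which $z_\tau$ is added at time $\tau$. If the free particle departs
during the window, we count this departure in the second evolution and read
$h_\ve(t-\tau,z_\tau)$ as the corresponding value of $\vp$.

The two values $V^1,V^2$ of $V_t$ agree if no cluster touches $z$. By (\ref{Q}),
\begin{equation}\label{onestep}
h_\ve(t,z)-h_\ve(t-\tau,z_\tau)=\int_{\Gamma\ne\emptyset}
\E\big[r_zr_\Gamma(V^1-V^2)\big]\,dQ_z(\Gamma).
\end{equation}
Regard $z$ and $\Gamma$ as seeds added to $\omega$. Lemma \ref{cloud} (c) bounds the
$L^2$ norm of the random variable by $C_T(b(z)+b(\Gamma))$. With (\ref{touch}) we
obtain
\begin{equation}\label{lip}
|h_\ve(t,z)-h_\ve(t-\tau,z_\tau)|\le C_T(\tau+\ve)(1+|v|)^3 .
\end{equation}

\step{2} Let $z$ range over a compact subset of $\Omega\times\R^3$. By the second
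assertion of Lemma \ref{cluster}, families $\Gamma$ with more than one particle
contribute $O(\tau^2+\ve)$ to (\ref{onestep}). The same is true for overlaps at time
$0$ or $\tau$, and for partners so fast that $\partial\Omega$ is reached within the
window. There remains one particle $z_*$, which hits $z$ at a time $s$, with the
measure $\lambda((v-v_*)\cdot e)_+M(v_*)\,ds\,de\,dv_*$.

The deflected or undeflected paths touch $\omega$ with probability
$O((\tau+\ve)(1+|v_*|))$. By the Cauchy--Schwarz inequality we may disregard this
event, with a total error $O(\tau^{3/2})+o(1)$. Both evolutions then continue at
time $\tau$ from a state of law $\pi$ with two added particles. By Remark
\ref{chaos}, their effects add up in the limit. Hence (\ref{onestep}) equals
\[
\lambda\int_0^\tau\!\!\iint((v-v_*)\cdot e)_+M(v_*)
\big(h_\ve(z')+h_\ve(z_*')-h_\ve(z)-h_\ve(z_*)\big)\,de\,dv_*\,ds
\]
up to $O(\tau^{3/2})+o(1)$ in $L^1_{\rm loc}$. Here $h_\ve=h_\ve(t-\tau,\cdot)$, and the
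four phase points are taken at time $\tau$.

\step{3} Let $h$ be a weak limit of $h_\ve$ along a subsequence. Integrate the last
relation against a smooth function of compact support, and transfer the shifts in
$t$ and $x$ to this function. Let $\ve\to0$, divide by $\tau$, and let $\tau\to0$.
This gives
\[
\partial_th=v\cdot\nabla_xh+\lambda Lh .
\]
By (\ref{lip}), $h$ is Lipschitz along characteristics, $h(0)=0$, and $h=\vp$ on
$\Sigma_+$. Moreover, the values of $h_\ve$ on $\Sigma_-$ converge weakly to those
of $h$. Green's formula in $L^2(M\,dz)$ and (\ref{stat}) yield
\[
\|h(T)\|^2\le T\|\vp\|^2_{L^2(\sigma)},\qquad
\langle h(T),g\rangle=TK-\int_0^T\int_{\Sigma_-}uh\,d\sigma\,dt .
\]
Together with (\ref{cov}), this proves the lemma.
\end{proof}

\section{Response over Unbounded Times}

\begin{lemma}\label{compare}
Let $X$ have law $\pi$. Let $X^{\rm pl}$ and $X^{\rm ex}$ be the states after a plain
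and after an exchange window. Uniformly over bounded functions $G$ of the state,
\[
\|G(X^{\rm ex})-G(X)\|\le C\|G(X^{\rm pl})-G(X)\|+o(1)\sup|G| .
\]
\end{lemma}

\begin{proof}
{\it Step 1 } An {\it ejection} is a cluster of two real particles, exactly one of
which is in $\Omega$ at time $0$, and none of which is in $\Omega$ at time $\delta$.
Call a real one-particle cluster $z$ {\it resident} if its path $x(t)$ stays in
$\Omega$ during the window. Its speed is then at most $d/\delta$.

For resident $z$ we define a probability measure $q_z$ on ejections of $z$. The
collision time $s$ is uniform in $[\delta/3,2\delta/3]$. The relative velocity
$v_*-v$ is uniform in the shell with radii $10d/\delta$ and $20d/\delta$. The vector
$e$ is uniform among those which make an angle between $\pi/6$ and $\pi/3$ with
$v-v_*$. We condition on $x(s)+\ve e\in\Omega$, which has probability at least $1/3$
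for small $\ve$.

The incoming partner and both outgoing particles have speed at least $4d/\delta$, so
we do obtain an ejection. The $\nu$-measure of this cluster is
$d\nu(z)\,\lambda M(v_*)((v-v_*)\cdot e)\,ds\,de\,dv_*$. Therefore
\begin{equation}\label{rho}
d\nu(z)\,dq_z(\gamma)=\rho(\gamma)\,d\nu(\gamma)\qquad\mbox{with}\quad\rho\le C .
\end{equation}

\step{2} Let $w_z(\omega):=\int r_\gamma(\omega)\,dq_z(\gamma)$. We claim that, for some
$w_0>0$ and uniformly in resident $z$,
\begin{equation}\label{conc}
\Prob(r_z=1,\ w_z<w_0)=o(\ve^2).
\end{equation}
Let $\gamma'$ be a cluster which does not touch $z$, and let $b=b(\gamma')$. Then
$|D_{\gamma'}w_z|\le k(\gamma'):=q_z\{\gamma:\gamma\nsim\gamma'\}$, and only the three
fast flights of $\gamma$ matter. Relative to $x(t)$, each of them stays within $\ve$
of $(t-s)\bar v$, where $(s,\bar v)$ has a bounded density of bounded support. So
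$(t-s)\bar v$ has a density of at most $C|y|^{-2}$ at the point $y$.

Let $y_i(t)$ be the positions of the particles of $\gamma'$ relative to $x(t)$. A
touch implies that $|(t-s)\bar v-y_i(t)|\le3\ve$ during a time of at least
$c\ve/\sqrt b$. Hence
\begin{equation}\label{k}
k(\gamma')\le C\sqrt b\sum_i\int_0^\delta\frac{\ve^2}{(|y_i(t)|+\ve)^2}\,dt .
\end{equation}
By the Cauchy--Schwarz inequality and (\ref{dens}),
$\int k^2d\nu\le C\mu\ve^3\le C\ve$.

We also need a pointwise bound. Put $\alpha:=1/20$, $R:=\ve^{1-\alpha}$, and
$\phi(y):=(R^2+|y|^2)^{1/2}$. The sum $\sum_i\nabla\phi(y_i)\cdot\dot y_i$ is a local
form of the virial used in \cite{IP89}. It is bounded by $Cb$, and it does not
decrease at collisions because $\phi$ is convex. Its jumps at reflections add up
to at most $Cb$. Since $\nabla^2\phi\ge c/R$ for $|y|\le R$,
\[
\sum_i\int_0^\delta1_{|y_i|\le R}\,|\dot y_i|^2\,dt\le CRb .
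\]
The total time with $|y_i|\le R$ and $|\dot y_i|>\ve^{1/2-\alpha}$ is thus at most
$Cb\ve^\alpha$. Let $\Theta(\gamma')$ be the total time with $|y_i|\le R$ and
$|\dot y_i|\le\ve^{1/2-\alpha}$. By (\ref{dens}),
$\int\Theta\,d\nu\le C\ve^{5/2-6\alpha}$.

Call $\gamma'$ exceptional if $\Theta>\ve^\alpha$ or $b>(\log\ve)^2$. Since
$5/2-7\alpha>2$, the exceptional clusters have $\nu$-measure $o(\ve^2)$. For the other
clusters, (\ref{k}) gives $k\le Cb^{3/2}\ve^\alpha\le\ve^{\alpha/2}$.

Condition $\omega$ on containing no exceptional cluster and no cluster which touches
$z$. This is a hard-core gas with a restricted intensity. Ejections have
$\ell(\gamma)\le C$, so that $\E w_z\ge2w_0$ for a constant $w_0>0$. The function
$f:=\ve^{-\alpha/2}(\E w_z-w_z)$ satisfies $|Df|\le1$ and $\int(Df)^2d\nu\le1$. Lemma
\ref{calc}, applied to $e^{\zeta f/2}$ with $0<\zeta\le1/2$, gives
\[
\E e^{\zeta f}\le(1-2\zeta^2)^{-1}\big(\E e^{\zeta f/2}\big)^2 .
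\]
Iterating as in \cite{AS94}, we find $\E e^{f/2}\le C$. So $w_z<w_0$ has conditional
probability at most $C\exp(-w_0\ve^{-\alpha/2}/2)$. This proves (\ref{conc}).

\step{3} We may assume that $G$ is real. Write $G_0(\omega):=G(X)$ and
$G_1(\omega):=G(X^{\rm pl})$. Let $\mathcal S$ consist of the one-particle clusters and
the ejections. Let $H$ be $G_0$ minus its conditional expectation given the
clusters outside $\mathcal S$. The map $\omega\mapsto\tilde\omega$ preserves these
clusters, and $G(X^{\rm ex})=G_1(\tilde\omega)$. Hence
\begin{equation}\label{H}
\|G(X^{\rm ex})-G(X)\|\le\|G_1-G_0\|+2\|H\| .
\end{equation}
Lemma \ref{calc} for the conditional gas gives a field $a$ on $\mathcal S$ with
\[
\|a\|_{\mathcal S}^2\le2\|H\|^2,\qquad
\|H\|^2=\E\int_{\mathcal S}r_\gamma a_\gamma D_\gamma G_0\,d\nu .
\]
We move this field from the resident particles to their ejections. Let
$\mathcal S_1$ be the set of clusters in $\mathcal S$ which have no real particle in
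$\Omega$ at time $\delta$. With $z$ the ejected particle of $\gamma$, put
\[
\hat a_\gamma:=1_{\mathcal S_1}(\gamma)a_\gamma+\rho(\gamma)\,a_z\,
\frac{r_z}{\max(w_z,w_0)} .
\]
The last quotient is bounded. By (\ref{touch}), the $\nu$-integral of its squared
differences $D_{\gamma'}$ is bounded uniformly in $\omega$. With (\ref{rho}) we obtain
$\|\hat a\|_{\mathcal S}\le C\|a\|_{\mathcal S}$.

The field $\hat a$ is supported on $\mathcal S_1$, where $D_\gamma G_1=0$. For an
ejection of $z$ we have $D_\gamma G_0=D_zG_0$. On $\mathcal S\setminus\mathcal S_1$ we
have $D_\gamma G_0=0$ unless $\gamma$ is resident. Consequently,
\begin{align*}
\big|\E[(G_0-G_1)D^*\hat a]-\|H\|^2\big|
&\le2\sup|G|\ \E\int_{\rm resident}r_z|a_z|1_{w_z<w_0}\,d\nu\\
&\le o(1)\sup|G|\,\|H\| ,
\end{align*}
by (\ref{conc}) and because the resident particles have measure at most $C\ve^{-2}$.
Since $\|D^*\hat a\|\le C\|H\|$, we obtain $\|H\|\le C\|G_1-G_0\|+o(1)\sup|G|$. Now
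apply (\ref{H}).
\end{proof}

Fix $N\ge1$ and $T:=N\delta$. Let $X_0,X_1,\ldots$ be the stationary chain whose
first $N$ windows are plain and whose later windows are exchange windows. Thus
$X_j=Z_{j\delta}$ for $j\le N$.

\begin{lemma}\label{contract}
There is $\vartheta<1$, independent of $N$, such that for all $j\ge0$
\[
\limsup_{\ve\to0}\mu^{-1/2}\big\|\E[U_T\,|\,X_{N+j}]\big\|\le
C\vartheta^j\sqrt T .
\]
\end{lemma}

\begin{proof}
Write $A(X_{N+j}):=\E[U_T|X_{N+j}]$ and $A':=\E[U_T|X_{N+j+1}]$. Both are functions
of the clusters $\omega$ of the window between these two states. By the Markov
property,
\begin{equation}\label{pyth}
\|A-A'\|^2=\|A\|^2-\|A'\|^2 .
\end{equation}
Let $\mathcal S$ be the set of real one-particle clusters which start in $\Omega$. They
are removed by the exchange, so $D_zA'=0$ for $z\in\mathcal S$ with $r_z=1$.

Apply Lemma \ref{calc} to $\pi$. We obtain a field $a_z$, which depends only on the
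initial state of the window, such that $\|A\|^2=\E\int_{\mathcal S}a_zD_zA\,d\nu$. Its
norm, as defined for the gas $\pi$, is at most $\sqrt2\|A\|$. Here $a_z:=0$ when $z$
overlaps a particle of the state. Define
\[
\hat a_z(\omega):=\int r_z(\omega)r_\Gamma(\omega)\,a_z(\omega+\Gamma)\,dQ_z(\Gamma),
\qquad z\in\mathcal S .
\]
By (\ref{Q}), $\E\hat a_z^2\le C\E a_z^2$. The difference $D_{z'}\hat a_z$ is the sum of
two terms. The first contains $D_{z'}a_z(\omega+\Gamma)$ and is estimated in the same
way. The second comes from the event that $z'$ touches $z$ or $\Gamma$. Its square
is at most
\[
Q_z\{\Gamma:z'\nsim z\mbox{ or }z'\nsim\Gamma\}\int r_zr_\Gamma\,
a_z(\omega+\Gamma)^2\,dQ_z .
\]
By (\ref{touch}), the integral of the first factor over $z'$ is at most
$C\int(1+b(\Gamma))\,dQ_z\le C$. These bounds are uniform in $z$ because
$\ell(z)\le d+2\delta$. Hence $\|D^*\hat a\|\le C\|A\|$, with $C$ independent of $N$
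and $j$. Furthermore, (\ref{Q}) gives
\begin{equation}\label{test}
\E[(A-A')D^*\hat a]=\E\int_{\mathcal S}a_z(\omega)\,D_zA(\omega^z)\,d\nu .
\end{equation}

By reversibility, $A$ is, up to a constant, the expectation of a sum over departures
for the chain which starts from the reversed state and runs through the windows in
reverse order. The difference $D_zA(\omega)-D_zA(\omega^z)$ is the expected second
difference of this sum for the seeds $z$ and $\omega-\omega^z$. By (\ref{Q}) and Remark
\ref{chaos}, it tends to zero in $L^2(M\,dz\otimes\Prob)$ on the event that there is
no overlap. So (\ref{test}) equals $\|A\|^2+o(\sqrt\mu)\|A\|$. It follows that
\[
\|A\|\le C\|A-A'\|+o(\sqrt\mu).
\]
The lemma follows by induction from (\ref{pyth}) and $\|U_T\|^2\le C\mu T$.
\end{proof}

\begin{lemma}\label{forget}
For fixed $N$,
\[
\liminf_{k\to\infty}\ k\,\limsup_{\ve\to0}\mu^{-1/2}
\big\|\E[U_T\,|\,X_0,X_{N+k}]\big\|=0 .
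\]
\end{lemma}

\begin{proof}
{\it Step 1 } Consider a cloud with $n\le b/B$ particles which satisfies (R2) up to
the end of window $l\ge N$, and fix a copy. Let $s_j$ be the number of cloud particles
in $X_j$, and $E_j$ the sum of their $|v|^2$. For $j>N$, such a particle has either
touched another one in window $j$, or it is a ghost which joined in this window. By
(R2) there are fewer than $n$ edges. So
\begin{equation}\label{life}
\sum_{N\le j\le l}s_j\le4n .
\end{equation}
Let $E(t)$ be the sum of $|v|^2$ over the real cloud particles in $\Omega$. The sum of
$x\cdot v$ over these particles grows at the rate $E(t)$ and increases at collisions.
It jumps by at most $d|v|$ when a particle starts or ceases to be counted, and each
of these happens at most once per particle. Hence $\int E(t)\,dt\le2db$. For $t$ in
window $j$, $E_j$ is at most $E(t)$ plus the energy of the arrivals and ghosts which
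join in this window. Therefore
\begin{equation}\label{load}
\sum_{N\le j\le l}(s_j+\delta E_j)\le(2d+6)b .
\end{equation}

\step{2} Let $m$ be a large integer, $n_j:=4^{\min(j,N+1)}m$, and $k:=n_{N+1}$. For
$\xi\in[0,T]\times\Sigma_-$, regard the additional arrival $\xi$ as a seed. Put
$I_\xi:=1$ if its cloud is regular up to window $N+k$ and $b_j\le n_j$ for
$1\le j\le N+k$. Otherwise put $I_\xi:=0$.

If $I_\xi=1$, then (\ref{life}) and $8n<k$ show that $s_j=0$ in both copies for some
$j$ between $N$ and $N+k$. The copies agree from then on. Let $D$ and $D^*$ now refer
to the Poisson process of the arrivals in $[0,T]$. We conclude that $D^*(uI)$ is
orthogonal to all functions of $(X_0,X_{N+k})$. Since $U_T=D^*u$, identity
(\ref{iso}) gives
\begin{align}\label{skor}
\begin{split}
\big\|\E[U_T|X_0,X_{N+k}]\big\|^2&\le\mu\int u^2\,\Prob(I_\xi=0)\,d\xi\\
&\quad+\mu^2\iint|u(\xi)u(\xi')|\,
\Prob(D_{\xi'}I_\xi\,D_\xi I_{\xi'}\ne0)\,d\xi\,d\xi',
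\end{split}
\end{align}
where $d\xi=dt\,d\sigma$. In terms of germs, this is the measure $M\,dz$.

\step{3} Suppose that $D_{\xi'}I_\xi\,D_\xi I_{\xi'}\ne0$. Then the two clouds meet, say
in window $j$. Each of them satisfies the conditions of Step 2 either with or
without the other seed. So both are regular until they meet, and the joint size
satisfies $b_i\le2n_i$ for $1\le i<j$.

The cloud of one seed, with or without the other seed, is contained in the joint
cloud. It inherits regularity, and its size is not larger, by conservation of
energy. Hence there is a first window $l\ge j$ at whose end the joint cloud is
irregular or has size $b:=b_l>n_l$. Otherwise $I_\xi$ would not depend on $\xi'$. The
case $b\le n_l$ has measure $o(\ve^2)$ by Lemma \ref{generic} (c).

In the case $b>n_l$ we use $\Lambda^*\otimes\Lambda^*$ before the meeting and $\Lambda$
afterwards. We integrate the weight $e^{b/16}$ step by step. In each window we divide
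it by the factor $e^{\eta\beta}$ of Lemma \ref{cloud} (b) and, for $\Lambda^*$, by the
number of choices of the kept particles. These divisors are determined by the
preceding part of the history, so each step has integral at most one. By
(\ref{eta}) and $B=10^4$, their logarithms are bounded as follows.
\begin{itemize}
\item A plain window $i$ contributes at most $4\eta b_i+4b_i/B\le b_i/256$. The sum
over the plain windows up to $l$ is at most $(n_l+b)/256\le b/128$.
\item Condition (R2) holds before window $l$. By (\ref{life}) and (\ref{load}), the
exchange windows together contribute at most
$4(2d+6)\eta b+20(\log2)b/B\le b/256$.
\item The additional use of Lemma \ref{cloud} (b) at the meeting contributes at most
$b/256$.
\end{itemize}
The remaining weight is at least $e^{3b/64}$. The meeting gives the factor
$C\ve^2b^5$ of Remark \ref{meet}, and the weights of the seeds are integrable against
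$M$. Sum over the integer part of $b>m$, over $j$ and $l$, and over the windows of the
seeds. The last term of (\ref{skor}) is then at most
\[
\mu\big(C_Nk^2e^{-m/32}+o(1)\big).
\]
The first term of (\ref{skor}) has the same bound. Here there is only one cloud, we
use $\Lambda$ throughout, and Lemma \ref{generic} (a) replaces (c). Since
$k=4^{N+1}m$, the lemma follows as $m\to\infty$.
\end{proof}

\begin{theorem}\label{main}
Let $\Omega$, $u$, and $\vp$ be as in Section 2, and let $\lambda>0$ be arbitrary. Then
$K_\ve(p)\to K$ as $(\ve,p)\to(0,0)$. In particular,
\[
\lim_{\ve\to0}\ \limsup_{p\to0}\,|K_\ve(p)-K|=0 .
\]
\end{theorem}

\begin{proof}
{\it Step 1 } Take any sequence $(\ve,p)\to(0,0)$. Put
\[
W_t:=\int_{[t,\infty)}e^{-p(s-t)}\,dV_s,\qquad F(Z_t):=\E[W_t\,|\,Z_t].
\]
The departures form a Poisson process, so $\|F\|^2\le\|W_0\|^2\le C\mu/p$. Let
\[
Y:=\int_0^\delta e^{-ps}\,dV_s+e^{-p\delta}F(Z_\delta)-F(Z_0).
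\]
The decomposition $W_0-F(Z_0)=Y+e^{-p\delta}(W_\delta-F(Z_\delta))$ is orthogonal. By
stationarity, $\|Y\|^2\le(1-e^{-2p\delta})\|W_0\|^2\le C\mu$. Consequently
\begin{equation}\label{incr}
\|F(Z_\delta)-F(Z_0)\|\le C\sqrt\mu .
\end{equation}
We shall not need a bound on $F$ itself which is uniform in $p$.

An arrival at time $t$ does not affect earlier departures. By the Mecke formula and
stationarity, $\E[U_TW_0]$ is thus a constant times $\int_0^Te^{-pt}dt$. As
$T\to\infty$ it tends to $p\int_0^\infty e^{-pt}\E[U_tV_t]\,dt$, because
$W_0=p\int_0^\infty e^{-pt}V_t\,dt$. So the constant is $\mu K_\ve(p)$. Split $W_0$ at time
$T=N\delta$, and note that $U_T$ is independent of $Z_0$. We obtain
\begin{equation}\label{split}
K_\ve(p)\int_0^Te^{-pt}dt=\frac1\mu\E[U_TV_T]+\frac{e^{-pT}}{\mu}
\E\big[U_T(F(Z_T)-F(Z_0))\big]+O_T(p).
\end{equation}

\step{2} Let $\bar U:=U_T/\sqrt\mu$ and $\Delta_j:=(F(X_{j+1})-F(X_j))/\sqrt\mu$. For
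$j<N$, (\ref{incr}) says that $\|\Delta_j\|\le C$. For $j\ge N$, apply Lemma
\ref{compare} to $G=\exp(i\zeta F/\sqrt\mu)$. This gives
$\E|1-e^{i\zeta\Delta_j}|^2\le C\zeta^2+o(1)$. Averaging over $0\le\zeta\le1/R$, we find
\[
\limsup\E\min(\Delta_j^2,R^2)\le C\qquad\mbox{for every }R>0 .
\]
Along a subsequence, $(\bar U,\Delta_0,\Delta_1,\ldots)$ therefore converges in law to
some $(U^\infty,\Delta_0^\infty,\Delta_1^\infty,\ldots)$ with
$\|\Delta_j^\infty\|\le C$. Since $\bar U$ has a bounded fourth moment, the second term
on the right-hand side of (\ref{split}) converges to
$\sum_{j<N}\E[U^\infty\Delta_j^\infty]$.

Truncate $\Delta_{N+j}$ at the level $R$. Apply the Markov property and Lemma
\ref{contract}, pass to the limit, and let $R\to\infty$. This yields
\begin{equation}\label{tail}
|\E[U^\infty\Delta_{N+j}^\infty]|\le C\vartheta^j\sqrt T,\qquad j\ge0 .
\end{equation}
The sum $\sum_{j<N+k}\Delta_j$ is a function of $(X_0,X_{N+k})$. Its limit has norm at
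most $C(N+k)$. The same truncation and Lemma \ref{forget} show that
\[
\liminf_{k\to\infty}\Big|\sum_{j<N+k}\E[U^\infty\Delta_j^\infty]\Big|=0 .
\]
With (\ref{tail}) we conclude that
$|\sum_{j<N}\E[U^\infty\Delta_j^\infty]|\le C\sqrt T$, where $C$ does not depend on $N$.

\step{3} Relation (\ref{split}) and Lemma \ref{finite} now give
$\limsup|K_\ve(p)-K|\le C/\sqrt T$. Let $N\to\infty$.
\end{proof}

Let $\theta$ be smooth on $\overline\Omega$ and harmonic in $\Omega$, and put
$\psi(v):=(|v|^2-5)/2$. Changing the temperature of the reservoir at
$x\in\partial\Omega$ from $1$ to $1+s\theta(x)$, at constant pressure, corresponds to
first order to $u=\theta\psi$. The {\it heat current} is the current of $\psi$, that
is, the energy current minus the enthalpy carried by the particle current. For
$\chi\in C^1(\overline\Omega)$ choose $\vp=\chi\psi$. The response of the net outward heat
current, integrated against $\chi$, is
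\[
{\cal Q}_{\ve,p}(\chi):=\mu\Big(K_\ve(p)-\int_{\Sigma_-}\chi\psi u\,d\sigma\Big).
\]
The function $v\psi$ is orthogonal to the kernel of $L$. The Chapman--Enskog heat
conductivity is
\[
\kappa:=-\frac13\int v\psi\cdot\Psi\,M\,dv>0,\qquad\Psi:=L^{-1}(v\psi).
\]

\begin{theorem}\label{fourier}
The limit of $\ve^2{\cal Q}_{\ve,p}(\chi)$ as $(\ve,p)\to(0,0)$ exists for every
$\lambda>0$. For $\lambda\ge1$, with $C$ independent of $\lambda$,
\[
\Big|\lim_{(\ve,p)\to(0,0)}\ve^2{\cal Q}_{\ve,p}(\chi)+\kappa\int_{\partial\Omega}
\chi\,\partial_n\theta\,dS\Big|\le\frac{C}{\sqrt\lambda}\,.
\]
\end{theorem}

\begin{proof}
By Theorem \ref{main} and $L\psi=0$, the limit equals
\[
\lambda\int_{\partial\Omega}\chi\int(v\cdot n)\psi g\,M\,dv\,dS=
\lambda\int_\Omega\nabla\chi\cdot\int v\psi g\,M\,dv\,dx .
\]
Write $g=\theta\psi+\lambda^{-1}\nabla\theta\cdot\Psi+g_1$. Then
\[
v\cdot\nabla_xg_1-\lambda Lg_1=-\lambda^{-1}\nabla^2\theta:(v\otimes\Psi),\qquad
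g_1=-\lambda^{-1}\nabla\theta\cdot\Psi\ \mbox{ on }\Sigma_- .
\]
By rotation invariance, $\Psi$ is a radial function times $v$. Since $\nabla^2\theta$
has trace zero, the source is orthogonal to the kernel of $L$. Let $y$ be the norm of
$g_1^\perp$ in $L^2((1+|v|)M\,dz)$. Green's formula and Remark \ref{known} give
$c\lambda y^2\le C\lambda^{-2}+C\lambda^{-1}y$, so that $y\le C\lambda^{-3/2}$. Therefore
\[
\lambda\int v\psi g\,M\,dv=-\kappa\nabla\theta+O(\lambda^{-1/2})\qquad\mbox{in }
L^2(\Omega).
\]
Finally,
$\int_\Omega\nabla\chi\cdot\nabla\theta\,dx=\int_{\partial\Omega}\chi\,\partial_n\theta\,dS$.
\end{proof}

\end{document}
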